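\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\U}{\mathscr U}
\newcommand{\tB}{\widetilde B}
\newcommand{\T}{\mathsf T}
\newcommand{\ii}{\mathrm i}
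\newcommand{\bv}{\mathbf v}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Vit}{Vit}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\dist}{dist}
\title{Positivity and mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the wrapped Floer cohomology of the positive real locus of a smooth, full rank cluster variety with a reddening sequence. This locus can be wrapped without meeting the zeros of the cluster variables, so positivity of intersections makes restriction to a seed torus triangular. A dimension count then identifies the Floer cohomology with the functions on the dual variety.

We obtain a direct proof of the theorem of Hu and Shende that full rank upper cluster varieties with sub-peelable mutable matrix satisfy equivariant cluster homological mirror symmetry. The proof has no induction on Fukaya categories and no reduction to principal coefficients. Sub-peelability serves only to provide smoothness and a reddening sequence.
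\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A cluster variable is a Laurent polynomial with positive coefficients. It therefore has no zeros near the positive real locus of the cluster variety, even at infinity. The point of this article is that the positive locus can be wrapped entirely within this zero-free region, and that this fact nearly determines its Floer cohomology.

We use it to give a direct proof of the main theorem of Hu and Shende \cite{Ice}. Homological mirror symmetry had earlier been established for truncated cluster varieties \cite{GL}, in acyclic cases \cite{Hl}, and for sink-recurrent seeds \cite{HS}. The theorem of \cite{Ice} covers the following class.

\begin{definition}
A skew-symmetrizable matrix is \emph{peelable} if it can be built from the empty matrix by mutating and by adjoining sinks or sources. It is \emph{sub-peelable} if it is a principal submatrix of a peelable matrix.
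\end{definition}

We fix notation. Let $B$ be an integer $m\times m$ matrix with $BD=-DB^\T$, where $D=\operatorname{diag}(d_k)$ is positive. Let $\tB=\binom BC$ have $n=m+f$ rows and linearly independent columns $b_1,\dots,b_m$; this is the \emph{full rank} condition. Write $\U(\tB)$ for the upper cluster algebra, with frozen variables inverted, and $X=\cU(\tB)$ for its spectrum. For $C=I_m$ we write $\cU_{\mathrm{prin}}(B)$. A seed $s$ has variables $z_{s,1},\dots,z_{s,n}$, the last $f$ of them frozen. It has a torus $T_s\subset X$, with unitary locus $L_s$. All the $T_s$ have the same positive real locus $L$. For the initial seed $s_0$ we omit the subscript on $z$ and $T$, and we put $\hat y_k=z^{b_k}$.

The mirror is the stack
\[
 \cX=[P^\vee/\mathbb H],\qquad P^\vee=\cU_{\mathrm{prin}}(-B^\T)\times(\C^*)^f,\qquad \mathbb H=(\C^*)^m.
\]
Here $\mathbb H$ acts with weights $[\,I_m\mid\tB^\T]$ on the initial coordinates $(x_1,\dots,x_m;y_1,\dots,y_n)$ of $P^\vee$. The invariant functions $\chi_i=y_i\prod_jx_j^{-\tB_{ij}}$ are coordinates on a torus chart, and mutation at $k$ transforms them by
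\begin{equation}\label{eq:mut}
 \chi'_k=\chi_k^{-1},\qquad \chi'_i=\chi_i\,\chi_k^{[-\tB_{ik}]_+}(1+\chi_k)^{\tB_{ik}}\quad(i\ne k).
\end{equation}
Matching $\chi_{s,i}$ with the $i$th coordinate circle of $L_s$ gives open embeddings $j_s:\Spec A_s\to\cX$, where $A_s=\C[H_1(L_s;\Z)]$. The torus $T_{\mathrm{fr}}=(\C^*)^f$ acts on $\cX$ by scaling $y_{m+1},\dots,y_n$. It acts on the wrapped Fukaya category of $X$ by tensoring with rank one local systems pulled back along the frozen variables.

\begin{definition}[\cite{Ice}]
A Liouville form $\lambda$ on $X$ is \emph{cluster-admissible} if it is of finite type and weakly Weinstein, $L$ is a properly embedded Lagrangian with $\lambda|_L=0$, and each $L_s$ is an exact Lagrangian with the following property. After adding to $\lambda$ the differential of a compactly supported function vanishing on $L$, some neighborhood of $L_s$ is a disk cotangent bundle with its canonical form, in which $L$ is a fiber. One then has Viterbo functors
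\[
 \Vit_s:\Fuk(X)\to\Fuk(T^*L_s)=\Perf(A_s),\qquad \Vit_s(L)=A_s.
\]
\emph{Equivariant cluster mirror symmetry} consists of such a form, a $T_{\mathrm{fr}}$-equivariant equivalence $\Phi:\Perf(\cX)\to\Fuk(X)$, an isomorphism $\Phi(\OO)\cong L$, and equivariant isomorphisms $\Vit_s\Phi\simeq j_s^*$ for all $s$, whose values on $\OO$ are those induced by $\Phi(\OO)\cong L$.
\end{definition}

\begin{theorem}[Hu--Shende \cite{Ice}]\label{thm:main}
Let $\tB$ have full rank, with $B$ sub-peelable. Then $X$ is smooth affine of finite type, and it has a cluster-admissible Liouville form isomorphic to that of its affine K\"ahler structure. The stack $\cX$ is smooth and Deligne--Mumford, and it is a smooth affine scheme if $\Z^n/\tB\Z^m$ is torsion free. The pair satisfies equivariant cluster mirror symmetry.
\end{theorem}

We deduce this from a statement which does not mention peeling.

\begin{theorem}\label{thm:general}
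The conclusions of Theorem~\ref{thm:main} hold for every full rank $\tB$ such that $B$ has a reddening sequence and $\cU_{\mathrm{prin}}(B)$ and $\cU_{\mathrm{prin}}(-B^\T)$ are smooth of finite type.
\end{theorem}

The proof in \cite{Ice} has three mechanisms. A sink is adjoined by a Weinstein handle attachment, whose Fukaya category is computed by the gluing theory of \cite{HS}. Vertices are frozen by a localization argument, which rests on the Neeman--Thomason classification and on Pomerleano's finiteness results for symplectic cohomology. General coefficients are then reached from principal ones by descent along a $\Z^m$-cover. None of these appears here, and we use no result of \cite{Ice}.

They are replaced by one calculation, which we sketch for $\cX$ a scheme. Near $L$, including its part at infinity, the symplectic geometry can be made toric. So $HW^*(L,L)$ lies in degree zero and is generated by chords $\theta_p$, $p\in\Z^n$. Restriction to $L_s$ counts holomorphic triangles, and a cluster variable has a nonnegative number of zeros on each of these. This bounds the exponents in $\Vit_s(\theta_p)$ by the tropical mutation of $p$. The triangles without zeros lie in the seed torus, where the count is known, so the leading coefficient is nonzero. The dual upper cluster algebra has a basis of the same triangular shape, and comparing dimensions shows that the two rings agree. A formal argument with Calabi--Yau structures then shows that $L$ generates.

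Several ideas are borrowed. Computing the Floer cohomology of a positive real section goes back to Abouzaid \cite{Ab06} for toric varieties, and to Pascaleff \cite{Pa} and Pomerleano \cite{Po} for log Calabi--Yau varieties. The last of these is the closest precedent for our strategy, and Lemma~\ref{lem:gen} is a variant of its automatic generation criterion. Leading terms coming from curves in an open torus appear in the non-archimedean work of Keel and Yu \cite{KY}. Recognizing a basis from its degrees in two seeds is an idea of Qin \cite{Qin}. Section~\ref{sec:kahler} adapts the comparison of symplectic forms in \cite{HSinv} and \cite[Appendix~B]{HS}.

Fukaya categories are wrapped, split closed, $\Z$-graded and $\C$-linear, with trivial background class. Tori carry their Lie group spin structures. We write $I$ for the complex structure of $X$ and $d^cF=-dF\circ I$.

\medskip\noindent{\bf AI statement.} This article was written by an AI system.

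\section{Algebra}

We use the following description of a full rank upper cluster algebra \cite[Corollary~1.9]{BFZ}.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\U(\tB)$ is the intersection of the Laurent rings of $s_0$ and its $m$ neighbors. Equivalently, a Laurent polynomial lies in $\U(\tB)$ if and only if, for all $k\le m$ and $j>0$, its coefficient of $z_k^{-j}$ is divisible by $(1+\hat y_k)^j$.
\end{enumerate}

\subsection{Smoothness}

The arguments here are standard; compare \cite{Mu,LS}.

\begin{lemma}\label{lem:regular}
For full rank $\tB$, whether $\cU(\tB)$ is smooth of finite type depends only on $B$. Call $B$ \emph{regular} in this case. Regularity is preserved by mutation, by passing to principal submatrices, and by adjoining a sink or source.
\end{lemma}

\begin{proof}
It suffices to compare $\tB$ with a matrix obtained by adding frozen rows $C'$. By full rank, $lC'=E\tB$ for some integer $l>0$ and some integer matrix $E$. Adjoin $l$th roots $v_a$ of the new frozen variables. This is a finite \'etale cover, on which $\hat y_k$ becomes $\prod_i(z_i\prod_av_a^{E_{ai}})^{\tB_{ik}}$. By \ref{A1}, the cover is the product of $\cU(\tB)$ with a torus. This proves the first claim.

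Mutation changes neither $\U$ nor the rank. By \ref{A1}, inverting $z_k$ amounts to declaring it frozen, which gives the claim for submatrices.

Let $k$ be a sink of $B$ whose complement is regular. Then $\hat y_k\in\U$, and $z_kb=1+\hat y_k$ for some $b\in\U$. So $X$ is covered by the open sets $z_k\neq0$ and $\hat y_k\ne0$. On the first, $k$ is frozen, and the mutable matrix is regular. On the second, the neighbors of $k$ are frozen, and the mutable matrix is $(0)\oplus B'$ with $B'$ regular. This matrix is regular too, since its principal variety is $\{ab=1+z\}\times\cU_{\mathrm{prin}}(B')$. For a source, use $\hat y_k^{-1}$.
\end{proof}

\begin{corollary}\label{cor:peel}
If $B$ is sub-peelable, then $B$ and $-B^\T$ are regular, and $B$ has a reddening sequence.
\end{corollary}

\begin{proof}
The map $B\mapsto-B^\T$ commutes with the three operations of Lemma~\ref{lem:regular}, which gives regularity. The same three operations preserve the existence of a reddening sequence, by \cite[Corollary~3.8]{LP} and \cite[Theorem~4.5, Remark~4.6, Lemma~4.9]{CL}.
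\end{proof}

From now on we assume the hypotheses of Theorem~\ref{thm:general}. By the tropical dualities of \cite{NZ}, the matrices $-B$ and $\pm B^\T$ also have reddening sequences. Since $X$ is smooth and affine, \ref{A1} shows that the complement of $T$ and its $m$ neighbors has codimension at least two. The form $\nu=\bigwedge_id\log z_i$ is preserved by mutation up to sign, so it extends to a nowhere vanishing volume form on $X$.

\subsection{The dual variety}\label{sec:dual}

Choose $\ba_1,\dots,\ba_m\in\Q^n$ with $\langle b_k,\ba_j\rangle=-\delta_{jk}$. If $\Z^n/\tB\Z^m$ is torsion free, choose them integral. Put
\[
 N=\Z^n+\textstyle\sum_j\Z\ba_j,\qquad \Gamma=N/\Z^n,\qquad r=|\Gamma|,\qquad\widehat\Gamma=\Hom(\Gamma,\C^*).
\]
The group $\Gamma$ acts on $T$ by multiplication by $e^{2\pi\ii p}$. It fixes every $\hat y_k$, so it acts on $X$, diagonally in every seed. Let $N_s\subset\Q^n$ be the lattice corresponding to $N$ in the seed $s$. Formula \eqref{eq:mut} extends to these lattices as
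\begin{equation}\label{eq:mutN}
 \chi'^{\,q}=\chi^p(1+\chi_k)^{\langle b_k,p\rangle},\qquad q_k=-p_k+\textstyle\sum_i[-\tB_{ik}]_+p_i,\qquad q_i=p_i\quad(i\neq k).
\end{equation}
Let $Y$ be the spectrum of the $\Gamma$-graded ring $\bigcap_s\C[N_s]$.

For $p=-\ba_k$, formula \eqref{eq:mutN} is an exchange relation. By the usual compatibility of the two kinds of mutation \cite[Proposition~2.2]{FG}, $Y$ is a full rank upper cluster variety. Its mutable variables are the $\chi^{\ba_j}$, its frozen monomials have exponents in $N\cap\ker\tB^\T$, its mutable matrix is $-B^\T$, and its $\hat y$-variables are $\chi_1,\dots,\chi_m$. In particular $Y$ is smooth. As in \cite[Proposition~3.10]{HS}, it is an atlas for the mirror.

\begin{lemma}\label{lem:stack}
We have $\cX\cong[Y/\widehat\Gamma]$, compatibly with the charts $j_s$.
\end{lemma}

\begin{proof}
For $h\in\Z^m$ put $\bar h=\sum_jh_j\ba_j$. Send the monomial on $P^\vee$ with $\mathbb H$-weight $h$ and $y$-exponent $v$ to $\chi^{v+\bar h}$. This map is multiplicative, it preserves mutable exponents, and it sends $\chi_i$ to $\chi_i$. It is a bijection from the monomials of weight $h$ to those with exponent in $\bar h+\Z^n$. By \ref{A1}, it identifies the weight $h$ functions on $P^\vee$ with $\OO(Y)_{[\bar h]}$. Hence $P^\vee=Y\times^{\widehat\Gamma}\mathbb H$, where $\widehat\Gamma\subset\mathbb H$ is dual to the surjection $h\mapsto[\bar h]$.
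\end{proof}

\subsection{Pointed bases}\label{sec:pointed}

We need three more facts. The last two use the reddening sequence.
\begin{enumerate}[label=(A\arabic*),start=2]
\item\label{A2} Cluster variables are Laurent polynomials with nonnegative coefficients \cite[Theorem~4.10]{GHKK}.
\item\label{A3} There is a seed $s_1$ such that, after renumbering, the expansion of each mutable $z_{s_1,i}$ contains $z_i^{-1}$ times a frozen monomial \cite[Section~2]{Qin}.
\item\label{A4} A full rank upper cluster algebra with a reddening sequence has a basis $\{\vartheta_g\}$, indexed by exponent vectors $g=g_{s_0}$, with the following property. In each seed $s$, the element $\vartheta_g$ is $z_s^{g_s}$ times an integer polynomial in the $\hat y_{s,k}$ with constant term $1$. The map $g\mapsto g_s$ is the tropical bijection: if $s'$ is the mutation of $s$ at $k$, then $g_{s'}$ is the leading exponent in $s'$ of $z_s^{g_s}(1+\hat y_{s,k})^{[-g_{s,k}]_+}$. See \cite{GHKK} and \cite[Theorem~1.2.1]{Qin}.
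\end{enumerate}

For $p\in\R^n$, let $p^s_i$ be the maximum of $\langle\cdot,p\rangle$ on the Newton polytope of $z_{s,i}$ in the initial seed. By \ref{A2}, mutation at $k$ replaces $p_k$ by
\begin{equation}\label{eq:trop}
 -p_k+\max\Big(\textstyle\sum_i[\tB_{ik}]_+p_i,\ \sum_i[-\tB_{ik}]_+p_i\Big).
\end{equation}
Write $q\le p$ if $p-q$ has nonnegative mutable coordinates and zero frozen coordinates. Let $P$ be the set of $p\in\R^n$ such that
\[
 p^{s}_i\le1\quad(s=s_0,s_1;\ i\le m),\qquad |p_i|\le1\quad(i>m).
\]
This is a convex rational polyhedron with $0$ in its interior, and \ref{A3} shows that it is bounded. Let $F_c\subset\OO(Y)$ consist of the functions all of whose exponents $q$, in both seeds $s_0$ and $s_1$, satisfy $q_i\le c$ for $i\le m$ and $|q_i|\le c$ for $i>m$. These spaces exhaust $\OO(Y)$.

\begin{lemma}\label{lem:count}
The ring $\OO(Y)$ has a basis $\vartheta_p$, $p\in N$, whose expansion in each seed $s$ is $\chi_s^{p^s}$ plus terms with exponent $<p^s$. The $\vartheta_p$ with $p\in cP$ form a basis of $F_c$. For some $c>0$, the $l$-fold products of elements of $F_c$ span $F_{lc}$ for all $l\geq1$.
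\end{lemma}

\begin{proof}
Negating an exchange matrix preserves the upper cluster algebra and inverts the $\hat y_k$. So we may apply \ref{A4} to $Y$ with $\hat y$-variables $\chi_k^{-1}$. The $k$th mutable exponent of $\chi^p$ is $-\langle b_k,p\rangle$. By \eqref{eq:mutN}, the highest power of $\chi'_k$ in $\chi^p(1+\chi_k^{-1})^{[\langle b_k,p\rangle]_+}$ is \eqref{eq:trop}. This gives the first claim.

Clearly $\vartheta_p\in F_c$ for $p\in cP$. Conversely, fix $s$ and $i\le m$. Among the $\vartheta_p$ occurring in a given function, take the one for which $p^s$ is largest in a lexicographic order starting with the $i$th coordinate. Its leading term cannot cancel, so $p_i^s\le c$ if the function lies in $F_c$. Frozen exponents are constant on each $\vartheta_p$. This gives the second claim.

For sufficiently divisible $c$, every point of $N\cap lcP$ is a sum of $l$ points of $N\cap cP$. The corresponding products of the $\vartheta_p$ lie in $F_{lc}$ and have distinct leading exponents, so they span it.
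\end{proof}

\begin{remark}\label{rem:sym}
The lemma applies to any lattice $N\supset\Z^n$ with $\tB^\T N=\Z^m$, and $X$ itself arises as $Y$ does from such data. To see this, take $N$ to be the character lattice of $T$, and identify $N_\Q$ with $\Q^n$ by a basis in $N$ which begins with $b_1,\dots,b_m$. The mutable exponents give a surjection $N\to\Z^m$. It has the form $-\tB_*^\T$, for an integer matrix $\tB_*$ with mutable part $-B^\T$. So $\OO(X)$ also has a filtration $F_c$ as in the lemma.
\end{remark}

The function
\[
 w=\sum_{i\le m}\big(z_i^r+z_{s_1,i}^r\big)+\sum_{i>m}\big(z_i^r+z_i^{-r}\big)\in\OO(X)^\Gamma
\]
has positive coefficients. Since $P$ is bounded, $0$ lies in the interior of $\Newt(w)$. So $w$ is proper on $L$, and $L$ is a connected component of $X(\R)$.

\section{Liouville geometry}

Let $\tau$ be complex conjugation. We call a function \emph{symmetric} if it is invariant under $\Gamma$ and $\tau$. A one-form or two-form is symmetric if it is $\Gamma$-invariant and changes sign under $\tau$, and a map is symmetric if it commutes with $\Gamma$ and $\tau$. A symmetric form vanishes on each $gL$, $g\in\Gamma$, and a symmetric isotopy preserves each $gL$.

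\subsection{The symplectic form}

Fix an invertible real $n\times n$ matrix $Q$ with
\begin{equation}\label{eq:Q}
 Qe_k=-Q^\T e_k=d_kb_k\quad(k\le m),\qquad Q+Q^\T\ge0.
\end{equation}
One choice is $Q=\left(\begin{smallmatrix}BD&-DC^\T\\ CD&I_f\end{smallmatrix}\right)$. It is invertible because $Qv=0$ forces first the frozen part of $v$ to vanish, and then the rest by full rank. For principal coefficients we may replace the block $I_f$ by $0$, which gives the form used in \cite{Ice}. On $T$, write $z_i=e^{u_i+\ii\theta_i}$ and put
\[
 \lambda_{s_0}=u^\T Q\,d\theta,\qquad\omega=d\lambda_{s_0}.
\]

\begin{lemma}\label{lem:omega}
The form $\omega$ extends to a symplectic form on $X$ with $\omega(v,Iv)\ge0$. On each $T_s$ it has a primitive $\lambda_s=u_s^\T Q_s\,d\theta_s$, where $Q_s$ satisfies \eqref{eq:Q} for the seed $s$. It has a symmetric primitive $\alpha$ on $X$ such that $\alpha-\lambda_s$ is exact on $T_s$ for every $s$.
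\end{lemma}

\begin{proof}
By \eqref{eq:Q}, the terms of $\lambda_s$ which involve $z_k$ are
\begin{equation}\label{eq:kterms}
 d_k\big(\log|\hat y_k|\,d\arg z_k-\log|z_k|\,d\arg\hat y_k\big).
\end{equation}
Define $\lambda_{s'}$ by replacing $z_k$ with $z_k/(1+\hat y_k)$, which is a monomial in the mutated seed $s'$. The monomial change of variables gives a matrix $Q_{s'}$ satisfying \eqref{eq:Q}; this is the usual compatibility of the Weil--Petersson form with mutation \cite{GSV}. The difference
\[
 \lambda_s-\lambda_{s'}=d_k\big(\log|\hat y_k|\,d\arg(1+\hat y_k)-\log|1+\hat y_k|\,d\arg\hat y_k\big)
\]
is closed. It is exact where $0<|\hat y_k|<1$, since its period around the circle $|\hat y_k|=\epsilon$ tends to zero with $\epsilon$.

The skew part of $Q$ contributes to $\omega$ the imaginary part of a holomorphic two-form. This is regular on all seed tori, hence on $X$. The symmetric part contributes a semipositive $(1,1)$-form in the frozen variables. So $\omega$ extends, and $\omega(v,Iv)\ge0$. It is nondegenerate because $\omega^n$ is a nonzero constant multiple of $\nu\wedge\bar\nu$.

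The group $H_2(X,L_{s_0})=H_2(X,T)$ is generated by meridian disks of the components of $X\setminus T$. Each component meets one of the open sets
\[
 X_k=\{z_i\ne0\text{ for }i\ne k\}=\{z_kb=1+\hat y_k\}.
\]
There it has a meridian disk on which $b=0$, $|z_k|\le1$, and the other $z_i$ are unitary constants. This disk has boundary on $L_{s_0}$, and $\omega$ vanishes on it. So $\omega$ has a primitive $\alpha$ which vanishes on $L_{s_0}$, and then $\alpha-\lambda_{s_0}$ is exact on $T$. Exactness passes from $s$ to $s'$, because the region $|\hat y_k|<1$ is a deformation retract of $T_{s'}$ contained in $T_s$. Finally, the $\lambda_s$ are symmetric, so we may average $\alpha$.
\end{proof}

\subsection{Comparison with the K\"ahler form}\label{sec:kahler}

\begin{lemma}\label{lem:growth}
There is a symmetric Morse function $R>e$ on $X$ such that $\log R$ is strictly plurisubharmonic, and $R=3+|\iota|^2$ outside a compact set for some closed algebraic embedding $\iota$ into affine space. In the metric defined by $dd^cR$,
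\[
 |dR|^2\lesssim R,\qquad\|\omega^{-1}\|\lesssim R.
\]
\end{lemma}

\begin{proof}
Take $F_c\subset\OO(X)$ as in the last claim of Lemma~\ref{lem:count} and Remark~\ref{rem:sym}, and let $\iota$ be its pointed basis. These functions are real, are eigenfunctions for $\Gamma$, and generate $\OO(X)$.

In logarithmic coordinates on $T_s$, the bivector $\omega^{-1}$ has constant coefficients given by $Q_s^{-1}$. So its $(2,0)$ part is a regular bracket on $X$ which is log-canonical in each seed. It follows that $\{F_c,F_c\}\subset F_{2c}$, and the brackets of the $\iota_j$ are quadratic in $\iota$. The $(1,1)$ part is given by the symmetric part of $Q^{-1}$, namely $\frac12Q^{-1}(Q+Q^\T)Q^{-\T}$. It is thus built from the logarithmic vector fields in the directions $Q^{-1}e_i$, $i>m$. By \eqref{eq:Q} these fields annihilate every $\hat y_k$, so the $\iota_j$ are eigenfunctions for them. Hence $\|\omega^{-1}\|\lesssim3+|\iota|^2$. The other bound is clear.

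The polynomial $3+|\iota|^2$ is proper and has finitely many critical values. A small compactly supported symmetric perturbation makes it Morse \cite{Wa}.
\end{proof}

The form $\beta=d^cR$ is the affine K\"ahler Liouville form. It is Weinstein and of finite type, and it is complete because $|dR|^2\lesssim R$. The next statement is a version of \cite[Theorem~1.4]{HSinv}. We include a proof, along the lines of that one, since we need the path as well as its endpoint.

\begin{proposition}\label{prop:moser}
There is a path of symmetric one-forms $\alpha_t$ from $\alpha_0=\alpha$ to $\alpha_1=\beta$, with $d\alpha_t$ taming $I$ for $t>0$, and a symmetric isotopy $\Theta_t$ of $X$ such that $\Theta_t^*\alpha_t-\alpha$ is exact.
\end{proposition}

\begin{proof}
Put $\ell=\log R$. Choose a function $A(\ell)$ with $A'>0$, $A\ge e^\ell$ and $A\ge|\alpha|\,|d\ell|$, where these two norms are taken in the metric $dd^c\ell$. Join the following forms by straight segments:
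\[
 \alpha,\qquad\alpha+\ell\,d^c\ell,\qquad\alpha+A\,d^c\ell,\qquad A\,d^c\ell,\qquad e^\ell d^c\ell=\beta.
\]
Their differentials tame $I$, except at the starting point. The Moser field $W$, defined by $\iota_Wd\alpha_t=-\dot\alpha_t$, is symmetric. We must show that $\ell$ stays bounded along its trajectories.

On the third segment, $A\,dd^c\ell(W,IW)\le|\alpha(IW)|$, so $|d\ell(W)|\le1$. Reversing the fourth segment, we can write each of the other three as a fixed form plus $\phi_t(\ell)\,d^c\ell$, with $\phi_t$ increasing in both $t$ and $\ell$. Evaluating the Moser equation on $IW$ gives
\begin{equation}\label{eq:moser}
 \phi_t'\,d\ell(W)^2\le d\alpha_t(W,IW)=-\dot\phi_t\,d\ell(W).
\end{equation}
So along a trajectory $\ell$ is nonincreasing and $\phi_t(\ell)$ is nondecreasing. This bounds $\ell$ in both time directions, except as $t\to0$ on the first segment, where $\phi_t=t\ell$.

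In that case we know at least that $t\ell$ is bounded along the trajectory. So the semipositive form $\eta=d(t\ell\,d^c\ell)$ has norm $\lesssim1/R$ there, in the metric $dd^cR$. By \eqref{eq:moser},
\[
 |\iota_W\eta|^2\le\|\eta\|\,\eta(W,IW)\lesssim\ell\,|d\ell(W)|/R.
\]
Now use $\iota_W\omega=-\ell\,d^c\ell-\iota_W\eta$, together with $\|\omega^{-1}\|\lesssim R$ and $|d\ell|^2\lesssim1/R$. We get
\[
 |d\ell(W)|\lesssim\ell+\sqrt{\ell\,|d\ell(W)|}.
\]
Hence $|d\ell(W)|\lesssim\ell$, and $\ell$ stays bounded.
\end{proof}

\begin{corollary}\label{cor:adm}
The symmetric form $\lambda=\Theta_1^*\beta$ is cluster-admissible, with $d\lambda=\omega$.
\end{corollary}

\begin{proof}
It is Weinstein and of finite type because $\beta$ is. On $T_s$ we have $\lambda-\lambda_s=df_s$, where $f_s$ can be taken $\Gamma$-invariant and $\tau$-odd. Then $f_s$ vanishes on every $gL$. Subtract from $\lambda$ the differential of a cutoff of $f_s$, and use $(\theta_s,Q_s^\T u_s)$ as cotangent coordinates.
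\end{proof}

We grade $(X,\beta)$ by $\nu$, and $(X,\lambda)$ by pullback. The tori $\Theta_t(L_s)$ are totally real, and $\nu$ has constant phase on $L_s$. So $L_s$ has Maslov class zero, and the grading restricts to the standard one on $T^*L_s$.

\subsection{A toric model near the positive locus}\label{sec:toric}

Choose a smooth projective toric compactification $Z$ of $T/\Gamma$ whose fan refines the normal fans of $w$ and of all $z_{s_1,i}$. Let $\overline L\subset Z$ be the closure of the positive locus. By \ref{A2}, on each standard affine chart of $Z$, each of $w$ and $z_{s_1,i}^r$ is a monomial times a polynomial which is positive on $\overline L$. Let $U$ be a $\tau$-invariant neighborhood of $\overline L$ on which these polynomials have no zeros.

The part of $T$ lying over $U$ is contained in $T_{s_0}\cap T_{s_1}$. The part lying over a compact subset of $U$ is closed in $X$, since $w$ tends to infinity at the toric boundary. So a form compactly supported in $U$ pulls back to a smooth form on $X$.

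Let $\Delta_0$ be the polytope of an ample line bundle on $Z$, translated into the open positive orthant. Put $\Delta=\Delta_0+j\Newt(w)$, with $j$ so large that the interior of $\Delta$ contains $0$ and twice the Newton polytope of each coordinate of $\iota$. Summing over $\Gamma$-invariant monomials, define
\[
 \psi_T=\tfrac12\log\sum_{a\in\Delta}|z^a|^2,\qquad\psi_w=\tfrac12\log\sum_{a\in\Delta_0}|w^jz^a|^2+\mathrm{const}.
\]
Both $dd^c\psi_T$ and $dd^c\psi_w$ extend to K\"ahler forms on $U$, and $\psi_T-\psi_w$ extends smoothly to $U$. On $X$, the function $\psi_w$ is $-\infty$ outside $T\cap\{w\ne0\}$, and it is strictly plurisubharmonic where it is finite. Shrink $U$ and choose the constant so that $\psi_w\ge\log R+1$ over $U$.

Let $\psi$ be a regularized maximum of $\log R$ and $\psi_w$, equal to the maximum where the two differ by at least $1$. This is a symmetric, strictly plurisubharmonic exhaustion of $X$, equal to $\psi_w$ over $U$. Finally, put
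\[
 \lambda_T=d^c\psi_T=\mu\cdot d\theta,
\]
where $\mu:T\to\operatorname{int}\Delta$ is the moment map.

\begin{proposition}\label{prop:model}
There are a symmetric one-form $\lambda'$ on $X$ and a neighborhood $U'\subset U$ of $\overline L$ such that the following hold for all large $\Lambda$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The form $d\lambda'$ tames $I$, and $\lambda'=\lambda_T$ over $U'$.
\item There is an almost complex structure $J$ on $X$, tamed by $d\lambda'$ and on $T$ also by $d\lambda_T$, with $\lambda'=-d\psi\circ J$ near $\psi=\Lambda$. It equals $I$ outside a compact set lying over $U$.
\item The set $\overline X=\{\psi\le\Lambda\}$ is a Liouville domain for $\lambda'$. Its completion is identified with $(X,\lambda)$ by a symmetric, graded, exact symplectomorphism which preserves $L$ and is strict at infinity.
\item For $s=s_0,s_1$, this identification carries $L_s$, up to $\Gamma$-equivariant Hamiltonian isotopy, to a torus $K_s\subset\overline X\cap T_s$ which meets $L$ transversely in one point. As a parameterized torus, $K_s$ is equivariantly isotopic to $L_s$ within $T_s$.
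\end{enumerate}
\end{proposition}

\begin{proof}
We construct a homotopy of symmetric Liouville domains, starting from $\beta$, with all differentials taming $I$. Along it we carry $\Gamma$-invariant exact tori, starting from $\Theta_1(L_s)$. Moser's argument \cite[Proposition~11.8]{CE} then gives (iii) and the Hamiltonian isotopies in (iv).

\emph{Step 1: moving the tori into their charts.} Choose $t_0>0$ such that $\Theta_t(L_s)\subset T_s$ for $t\le t_0$ and both seeds. For $t\in[t_0,1]$, let $\psi_t$ interpolate linearly from $\psi$ to $R$.

The critical points of all the $\psi_t$ lie in one compact set. Indeed, $d\psi_t=a\,dR+b\,d\psi_w$ with $a,b\ge0$ not both zero, and $b=0$ unless $\psi_w\ge\log R-1$. Outside a compact set, the locus where some such combination vanishes is semialgebraic. If it were unbounded, it would contain a semialgebraic arc going to infinity, on which either $b=0$ or $\psi_w\ge\log R-1$ throughout. The functions with nonzero coefficient would tend to infinity along the arc, and so have eventually positive derivative. This is a contradiction.

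Choose $c$ with $\Theta_t(L_s)\subset\{\psi_t<c\}$ for all $t\in[t_0,1]$. Choose a symmetric compactly supported cutoff $\zeta$ equal to $1$ on every $\{\psi_t\le c+1\}$. Let $h$ be convex, with $h=0$ below $c$ and $h'=1$ above $c+1$. For small $\epsilon>0$, the forms
\[
 \epsilon\,\zeta\alpha_t+d^ch(\psi_t),\qquad t\in[t_0,1],
\]
have differentials taming $I$, equal $d^c\psi_t$ outside a compact set, and make $\Theta_t(L_s)$ an exact Lagrangian. The form at $t=1$ is joined to $\beta$ by a straight segment, along which $\Theta_1(L_s)$ stays exact. Let $\lambda_1$ be the form at $t=t_0$.

\emph{Step 2: making the form toric.} The form $\sigma=\lambda_T-\lambda_1$ extends smoothly over $U$, and $d\lambda_1$ extends to a form on $U$ taming $I$. Fix a $\tau$-invariant Hermitian metric on $Z$. Since $\sigma$ changes sign under $\tau$, it is conormal along $Z(\R)$. So there is a $\tau$-odd function $a$ near $\overline L$ with $da=\sigma$ at the points of $Z(\R)$, and hence $|\sigma-da|\lesssim\dist(\cdot,\overline L)$.

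For any $\delta>0$ there is a $\tau$-invariant cutoff $\zeta'$, equal to $1$ near $\overline L$ and supported within distance $\delta$ of it, with $|d\zeta'|\dist(\cdot,\overline L)\le\delta$. One obtains it by smoothing a slowly varying function of $\log\dist(\cdot,\overline L)$. For $t\in[0,1]$ put
\[
 \lambda_{1+t}=\lambda_1+t\big(\zeta'(\sigma-da)+d(\zeta'a)\big),\qquad\lambda'=\lambda_2.
\]
Then $\lambda'=\lambda_T$ near $\overline L$, and
\[
 d\lambda_{1+t}=(1-t\zeta')\,d\lambda_1+t\zeta'\,d\lambda_T+t\,d\zeta'\wedge(\sigma-da).
\]
The last term is $O(\delta)$, so these forms tame $I$ for small $\delta$. This proves (i).

The vector field dual to $-\zeta'(\sigma-da)$ is symmetric, supported over $U$, and of size $O(\delta)$. For small $\delta$, its flow is therefore defined on the compact torus $\Theta_{t_0}(L_s)$ for $t\in[0,1]$. It moves this torus through exact Lagrangians in $T_s$, and we let $K_s$ be the last of them. All these isotopies preserve $L$, so $K_s$ meets $L$ as $L_s$ does.

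\emph{Step 3: convexity.} Where $\psi$ is large, $\gamma=\lambda_{1+t}-d^c\psi$ is supported over a compact subset of $U$ and is bounded in the metric of $Z$. On this subset $|\nabla\psi|\to\infty$ as $\psi\to\infty$, since $\psi$ has logarithmic poles along the toric boundary. Put
\[
 Sv=v+\gamma(v)\frac{I\nabla\psi}{|\nabla\psi|^2},\qquad J=S^{-1}IS.
\]
Then $d\psi\circ S=d\psi$ and $d^c\psi\circ S=\lambda_{1+t}$, so $\lambda_{1+t}=-d\psi\circ J$. As $\psi\to\infty$, the structure $J$ converges uniformly to $I$, so it is eventually tamed by both $d\lambda_{1+t}$ and $d\lambda_T$. The Liouville field $v$ then satisfies $d\psi(v)=d\lambda_{1+t}(v,Jv)>0$. So all high sublevel sets of $\psi$ are Liouville domains, and the homotopy is complete. For (ii), take $t=1$ and multiply $\gamma$ by a bump function of $\psi$ equal to $1$ near $\Lambda$.
\end{proof}

\section{Floer cohomology of the positive locus}

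We use the following standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} In the cotangent bundle of a torus, the wrapped Floer cohomology of two fibers lies in degree zero. It has a basis indexed by homotopy classes of paths, and composition is concatenation. This identification is given by the action on Floer cohomology with the zero section and its local systems \cite{Ab12}. We write $\chi^p$ for the chord in the class $p$.
\item\label{F2} Viterbo restriction to a Weinstein subdomain is a homological epimorphism \cite{Sy}. It sends a Lagrangian on which the Liouville form vanishes to its intersection with the subdomain, and it induces isomorphisms on morphisms into compact exact branes of the subdomain \cite{AS,Sy,GPS2}.
\item\label{F3} Suppose $d\lambda$ tames $J$, and $\lambda=-d\psi\circ J$ near a regular level $\psi=\Lambda$. Consider a $J$-holomorphic polygon with corners below this level, and with boundary on Lagrangians on which $\lambda$ vanishes near and above this level. Then the polygon lies in $\{\psi\le\Lambda\}$ \cite[Lemma~7.2]{AS}.
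\item\label{F4} If $L^t$, $t\ge0$, is an isotopy of cylindrical Lagrangians whose speed in the Reeb direction is bounded below by a positive constant, then $HW^*(L^0,-)=\varinjlim HF^*(L^t,-)$ \cite[Lemma~3.29]{GPS1}.
\item\label{F5} On the surface $\{ab=1+z\}\subset\C^2\times\C^*$, the form $\operatorname{Im}(d\log z\wedge d\log a)$ has a Liouville primitive for which both unitary seed tori are exact. Equipped with rank one local systems related by \eqref{eq:mut}, these two tori are isomorphic in the Fukaya category. This is the wall-crossing formula of \cite[Lecture~11]{Se} and \cite{PT}. For this model, it is the case $\tB=\binom01$ of \cite[Theorem~1.3]{HS}.
\end{enumerate}

\subsection{Restriction to the seeds}\label{sec:V}

Give $gL$ the brane structure transported from $L$, and put
\[
 \cR=\bigoplus_{g\in\Gamma}HW^*(L,gL).
\]
Composition and translation by $\Gamma$ make this a $\Gamma$-graded ring. We will leave the translations implicit.

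A character $\rho$ of $N_s=\pi_1(L_s/\Gamma)$ is a $\Gamma$-equivariant rank one local system on $L_s$. The spaces $HF(gL,(L_s,\rho))$ are one-dimensional, and $\Gamma$ identifies them with each other. So $\cR$ acts on them by scalars. Letting $\rho$ vary gives a homomorphism of $\Gamma$-graded rings
\[
 V_s:\cR\to\C[N_s].
\]
It is unchanged by equivariant Hamiltonian isotopies of the torus. By \ref{F1} and \ref{F2}, the $A_s$-module $\bigoplus_g\Vit_s(gL)$ is $\C[N_s]$, and morphisms between the $gL$ act on it through $V_s$.

\begin{lemma}\label{lem:wall}
After composing each $V_s$, $s\ne s_0$, with the action of a suitable element of $\widehat\Gamma$, the maps $V_s$ agree under \eqref{eq:mutN}. In particular, $V_{s_0}(\cR)\subset\OO(Y)$.
\end{lemma}

\begin{proof}
Let $s'$ be the mutation of $s$ at $k$, and work in the open set $X_k=\{z_kb=1+\hat y_k\}$ of the seed $s$. Choose monomial coordinates $t,t_3,\dots,t_n$ in the variables other than $z_k$, such that $\hat y_k=t^c$ with $c>0$. By \eqref{eq:kterms},
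\[
 \lambda_s=d_k\big(\log|t^c|\,d\arg z_k-\log|z_k|\,d\arg t^c\big)+p_2\,d\arg t+\textstyle\sum_{j\ge3}p_j\,d\arg t_j,
\]
where the $p_j$ are linear in $\log|t|,\log|t_3|,\dots,\log|t_n|$. Replacing $(z_k,b)$ by $(z_ke^{-p_2/cd_k},\,be^{p_2/cd_k})$ absorbs the term $p_2\,d\arg t$. Since $Q_s$ is invertible, we may use $p_3,\dots,p_n$ as coordinates in place of the $\log|t_j|$.

This identifies $(X_k,\omega)$ with the product of $T^*(S^1)^{n-2}$ and a $c$-fold cover of the surface in \ref{F5}, with its form scaled by $d_k$. The tori $L_s$ and $L_{s'}$ become the products of the zero section with the preimages of the two seed tori. Isomorphisms persist under finite covers and products. Taking into account $z'_k=b\prod_iz_i^{[-\tB_{ik}]_+}$, we find $(L_s,\rho)\cong(L_{s'},\rho')$ in $X_k$ whenever the characters $\rho,\rho'$ of $\Z^n$ are related by \eqref{eq:mut}.

The Liouville form just used on $X_k$ differs from $\lambda$ by a closed form with no periods on $L_s$. As $H_1(L_s)\to H_1(X_k)$ is onto, the difference is exact. By \ref{F3}, the isomorphism therefore holds in $\Fuk(X)$. So $V_s$ and $V_{s'}$ agree on $HW^*(L,L)$.

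If $x\in HW^*(L,gL)$, then $x^r\in HW^*(L,L)$. So $V_{s'}(x)$ is $V_s(x)$ times an $r$th root of unity. Considering products $x^{r-1}x'$ shows that, for $V_s(x)\ne0$, this root of unity depends only on $g$. It is multiplicative in $g$, so it extends to a character of $\Gamma$. Now adjust the $V_s$ one at a time along the tree of mutations.
\end{proof}

The adjustment only rescales the identifications of $\Vit_s(gL)$ for $g\ne1$, and it does not change which monomials occur in $V_s$. We assume it has been made.

\subsection{Wrapping}

We now work in the model of Proposition~\ref{prop:model}. Write $\Delta=\{\langle\mu,\bv\rangle\le1\}$, with one vector $\bv$ for each facet. Fix a small $\eta>0$. Let $h$ be a smooth convex function, zero below $1-2\eta$, with $h(1-\eta)=1$. Let $\varphi(\mu)$ be the convex function, homogeneous of degree one, which equals $1$ on the smooth hypersurface $\sum_\bv h(\langle\mu,\bv\rangle)=1$. Put $H_0=h_1(\varphi)$, where $h_1$ is convex, zero below $1-\eta$, and of slope one above $1$.

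Then $\nabla H_0(\mu)$ is a nonnegative combination of those $\bv$ with $\langle\mu,\bv\rangle>1-3\eta$. The image $P'$ of $\nabla H_0$ is a compact convex neighborhood of $0$. For small $\xi\in\R^n$, put $H=H_0+\langle\xi,\mu\rangle$, and define
\[
 L^a=\{e^{\ii a\nabla H(\mu(z))}z:z\in L\}\subset T,\qquad a\ge0.
\]

\begin{lemma}\label{lem:near}
Given $\epsilon>0$, the following hold for sufficiently small $\eta$, for all $a$ in any bounded interval, and for $\xi$ sufficiently small depending on that interval.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $L^a$ lies over $U'$.
\item For $s=s_0,s_1$, the branch of $\arg z_{s,i}$ on $L^a$ obtained by continuation from $L$ is within $\epsilon$ of $(a\nabla H)^s_i$.
\item For $s=s_0,s_1$, the Lagrangian $L^a$ meets $K_s$ transversely in a single point, where $H_0=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
First take $\xi=0$. For small $\eta$, the vectors $\bv$ which occur in $\nabla H_0(\mu(z))$ lie in one cone of the fan, and $z$ is close to the corresponding stratum of $Z$. The rotations $e^{\ii a\nabla H_0(\mu(z))}$ fix this stratum pointwise. So the whole orbit of $z$, for all $a$, lies in an arbitrarily small ball around $z$ in $Z$. This gives (i).

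On this ball, $z_{s,i}^r$ is a monomial times a nonvanishing function whose argument is nearly constant. The exponent of the monomial maximizes, on the Newton polytope, every vector of the cone. This gives (ii).

For small $\eta$, the function $H_0$ vanishes near the part of the compact torus $K_s$ which lies over $U'$. This gives (iii). All three properties persist for small $\xi$.
\end{proof}

Fix $\epsilon<1/r$ and such an $\eta$. Then take $\Lambda$ so large that, over $U'$, we have $\varphi>1$ near and beyond $\partial\overline X$. Since $\lambda'=\lambda_T$ over $U'$, the $L^a$ are exact Lagrangians for both forms. Both forms vanish on $L^a$ where $\varphi\ge1$, because there $H$ is homogeneous up to a constant. For $\xi=0$, the speed of the isotopy along $\partial\overline X$ is $\varphi\ge1$. So by \ref{F4}, \emph{any given class in $HW^*(L,gL)$ comes from $HF^*(L^t,gL)$, for all large $t$ and small $\xi$}.

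For $a>b$, the points of $L^a\cap gL^b$ are the solutions of
\[
 (a-b)\nabla H(\mu)=2\pi p,\qquad p\in N,\quad[p]=g.
\]
We will only use finitely many times $a,b$ at once. By Sard's theorem, we may choose $\xi$ so that all the vectors $2\pi p/(a-b)-\xi$ are regular values of $\nabla H_0$. There are then no solutions with $\varphi\ge1$, where the Hessian is degenerate. By convexity, there is exactly one solution $\theta_p$ for each $p$ with
\begin{equation}\label{eq:range}
 2\pi p\in(a-b)(\xi+\operatorname{int}P'),
\end{equation}
and there are no others. The point $\theta_p$ is a nondegenerate minimum of $(a-b)H-2\pi\langle p,\mu\rangle$, so it has degree zero. Thus $HF^*(L^a,gL^b)$ lies in degree zero, with basis the $\theta_p$.

We count holomorphic curves for the structure $J$ of Proposition~\ref{prop:model}. To achieve transversality we perturb it, depending on the point of the domain, in a compact set over $U'$ and below the level $\Lambda$. This suffices because all corners of our polygons lie there. By \ref{F3}, the curves stay in $\overline X$. Moreover $J=I$ near the zeros of the variables of $s_0$ and $s_1$. Hence:
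\begin{equation}\label{eq:pos}
\parbox{0.85\textwidth}{\emph{the winding number of such a variable around the boundary of a polygon is nonnegative, and it is zero exactly when the variable has no zeros on the polygon.}}
\end{equation}
For a frozen variable the winding number is always zero.

\subsection{Positivity and mirrors}

We apply $V_s$ to $HF(L^a,gL^b)$ through its natural map to $HW(L,gL)$.

\begin{lemma}\label{lem:tri}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $s=s_0,s_1$, every exponent $q$ of $V_s(\theta_p)$ satisfies $q\le p^s$.
\item Let $\theta_{p'}$ and $\theta_p$ be generators for the pairs of times $(a,b)$ and $(b,c)$, where $a>b>c$. Their product is a nonzero multiple of $\theta_{p+p'}$, plus a combination of the $\theta_q$ with $q<p+p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We compute $V_s$ using the torus $K_s$. By Lemma~\ref{lem:near}(iii), continuation identifies the generator of $HF(L^a,K_s)$ with that of $HF(L,K_s)$. So $V_s(\theta_p)$ is a signed count of triangles with sides on $L^a$, $gL^b$, $K_s$, in counterclockwise order. A triangle contributes $\chi_s^q$, where $q\in N_s$ is the class of its side on $K_s$, traversed from $L^a$ to $gL^b$.

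Follow the boundary from $K_s$ along $L^a$ to $\theta_p$, and then back along $gL^b$. By Lemma~\ref{lem:near}(ii), the argument of $z_{s,i}$ changes by $((a-b)\nabla H)_i^s=2\pi p^s_i$. Along the remaining side it changes by $-2\pi q_i$. The total error in these two statements is less than $2\pi/r$, and $p^s_i-q_i\in\frac1r\Z$. So the winding number of $z_{s,i}$ is exactly $p^s_i-q_i$. Now apply \eqref{eq:pos}.

(ii) In the same way, $z_i$ has winding number $p_i+p'_i-q_i$ around a triangle with output $\theta_q$. By \eqref{eq:pos}, we have $q\le p+p'$, with equality exactly when the triangle lies in $T$.

It remains to count the triangles in $T$. The structure $J$ is tamed by $d\lambda_T$, and $\lambda_T=-d\psi_T\circ J$ outside a compact subset of $T$. A high sublevel set of $\psi_T$ is a Liouville domain for $\lambda_T$. Its completion is $T^*(S^1)^n$, in which our Lagrangians are wrapped cotangent fibers. Any $J$-holomorphic triangle in $T$ with these boundary conditions is also a triangle in $X$, so it lies in $\overline X$ by \ref{F3}. Hence the coefficient of $\theta_{p+p'}$ is the same as for the product in $T^*(S^1)^n$.

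In $T^*(S^1)^n$, the point $\theta_p$ is the only generator in its homotopy class. It persists as the first Lagrangian is wrapped further, because the convex set in \eqref{eq:range} grows with $a-b$. So it maps to a nonzero multiple of $\chi^p$ in wrapped Floer cohomology. By \ref{F1}, the product of $\theta_{p'}$ and $\theta_p$ is nonzero.
\end{proof}

\begin{theorem}\label{thm:floer}
The ring $\cR$ lies in degree zero, and $V_{s_0}:\cR\to\OO(Y)$ is an isomorphism.
\end{theorem}

\begin{proof}
Every class comes from some $HF^*(L^t,gL)$, which gives the first claim.

Let $\kappa(\theta_p)$ be the coefficient of $\chi^p$ in $V_{s_0}(\theta_p)$. By Lemma~\ref{lem:tri},
\begin{equation}\label{eq:mult}
 \kappa(\theta_{p'})\,\kappa(\theta_p)\ne0\quad\Longleftrightarrow\quad\kappa(\theta_{p+p'})\ne0.
\end{equation}
Fix $t>0$, and choose $t'>t$ with $-2tP'\subset\frac12(t'-t)P'$. Subdivide $[0,t']$, with $t$ as one of the division points, so finely that $\theta_0$ is the only generator for consecutive times. Take $\xi$ small and generic for these times.

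For consecutive times, the continuation element is a multiple of $\theta_0$, and $V_{s_0}$ sends it to $1$. So $\kappa(\theta_0)\ne0$ for consecutive times. By \eqref{eq:mult}, the same holds for the times $(t',0)$. Now let $\theta_p$ be a generator for $(t,0)$. By \eqref{eq:range} and the choice of $t'$, there is a generator $\theta_{-p}$ for $(t',t)$. Then \eqref{eq:mult} gives $\kappa(\theta_p)\ne0$.

The $V_{s_0}(\theta_p)$ thus have distinct leading exponents, so they are linearly independent. This makes $V_{s_0}$ injective on $\bigoplus_gHF(L^t,gL)$ for every $t$, and hence on $\cR$.

Given $c$, take $t$ so large that $\theta_p$ exists for every $p\in N\cap cP$. By Lemmas~\ref{lem:wall} and~\ref{lem:tri}(i), the corresponding $V_{s_0}(\theta_p)$ lie in $F_c$. They are independent, and by Lemma~\ref{lem:count} their number is $\dim F_c$. So they span $F_c$, and $V_{s_0}$ is surjective.
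\end{proof}

\begin{remark}
The proof does not depend on the convention relating chords to monodromies. Inverting all the $\chi_i$ turns \eqref{eq:mut} into the same formula for $-\tB$, and Lemma~\ref{lem:count} holds for $-\tB$ with the same vectors $p^s$.
\end{remark}

\section{When a full subcategory generates}

For a dg category $\cW$, we also write $\cW$ for its diagonal bimodule, and $\mathcal M^!$ for the dual of a perfect bimodule $\mathcal M$. We call $\cW$ \emph{$n$-Calabi--Yau} if it is smooth and $\cW^!\simeq\cW[-n]$. Extension of scalars $F_!$ along a functor $F$ commutes with duals of perfect bimodules. It is fully faithful if $F$ is. The functor $F$ is a homological epimorphism when $F_!$ carries the diagonal to the diagonal by the natural map.

\begin{lemma}\label{lem:gen}
Let $\Phi:\cE\to\cW$ be a fully faithful functor between nonzero $n$-Calabi--Yau categories. Suppose that:
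\begin{enumerate}[label=\textup{(\roman*)}]
\item $HH^0(\cW)$ has no idempotents other than $0$ and $1$;
\item there are functors $v_s:\cW\to\mathcal A_s$ such that both $v_s$ and $v_s\Phi$ are homological epimorphisms;
\item an element of $HH^0(\cE)$ is invertible if its image in every $HH^0(\mathcal A_s)$ is.
\end{enumerate}
Then the image of $\Phi$ split-generates $\cW$.
\end{lemma}

\begin{proof}
Let $\cP=\Phi_!\cE$, with its multiplication map $\epsilon:\cP\to\cW$. Since $\cP^!\simeq\cP[-n]$, the dual of $\epsilon$ is a map $\delta:\cW\to\cP$. The composite $\delta\epsilon$ is an element $u$ of $\Hom^0(\cP,\cP)=HH^0(\cE)$. By (ii), $v_{s!}\epsilon$ is an isomorphism, and so its dual $v_{s!}\delta$ is one too. By (iii), $u$ is invertible.

So $\epsilon u^{-1}\delta$ is a nonzero idempotent in $HH^0(\cW)$, and by (i) it is the identity. Thus $\cW$ is a retract of $\cP$. Every object of $\cW$ is then a retract of a module induced from $\cE$. Being compact, it is split-generated by the image of $\Phi$.
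\end{proof}

A Weinstein manifold satisfies Abouzaid's generation criterion \cite{CDGG,GPS2}. By Ganatra's theorems \cite{Ga}, it follows that $\Fuk(X)$ is $n$-Calabi--Yau and that $HH^*(\Fuk(X))\cong SH^*(X)$ as rings. So the next lemma verifies (i).

\begin{lemma}\label{lem:idem}
The ring $SH^0(X)$ has no idempotents other than $0$ and $1$.
\end{lemma}

\begin{proof}
Choose a smooth compactification of $X$ whose boundary $\bigcup D_i$ has simple normal crossings and supports an ample divisor $\sum k_iD_i$, $k_i>0$. Let $a_i$ be the order of the pole of $\nu$ along $D_i$. Since $\nu$ is a wedge of logarithmic differentials, $a_i\le1$.

By \cite[Theorem~1.1]{GP}, $SH^*(X)$ has an exhaustive multiplicative filtration by nonnegative weights, whose spectral sequence has first page
\[
 \bigoplus_{v\ge0}H^*(S_v)\,t^v.
\]
Here $S_v$ is the normal torus bundle of the open stratum indexed by the support of $v$, and $S_0=X$. The element $t^v$ has weight $\sum k_iv_i$ and degree $2\sum(1-a_i)v_i$. The product adds multiplicities and multiplies restrictions of classes.

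This page has nothing in negative degrees, so $\operatorname{gr}SH^0(X)$ is a subring of its degree zero part. That part has no nonzero element of square zero: if $x_vt^v$ is the lexicographically highest term of $x$, then $x^2$ contains $x_v^2t^{2v}\ne0$. So an element of $SH^0(X)$ of positive weight has a square of twice that weight, and it cannot be idempotent. The elements of weight zero come from $H^0(X)=\C$.
\end{proof}

\section{Mirror symmetry in the sub-peelable case}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemma~\ref{lem:regular}, $X$ and $Y$ are smooth affine of finite type. Lemma~\ref{lem:stack} gives the assertions about $\cX$, since $\Gamma$ is trivial in the torsion free case. Corollary~\ref{cor:adm} gives the Liouville form.

\emph{The functor.} The line bundles $\OO(g)$, $g\in\Gamma$, generate $\Perf([Y/\widehat\Gamma])$. The endomorphism algebra of their sum is the ordinary algebra $\cE=\OO(Y)\rtimes\widehat\Gamma$. By Theorem~\ref{thm:floer}, the endomorphism algebra of $\bigoplus_ggL$ has cohomology $\cE$, concentrated in degree zero. We obtain a fully faithful functor
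\[
 \Phi:\Perf(\cX)\to\Fuk(X),\qquad\Phi(\OO(g))=gL.
\]

\emph{Seeds.} By Section~\ref{sec:V} and Lemma~\ref{lem:wall}, the functors $\Vit_s\Phi$ and $j_s^*$ are given by the same ordinary $(\cE,A_s)$-bimodule $\C[N_s]$. This gives isomorphisms $\Vit_s\Phi\simeq j_s^*$. On the summand for $g=1$ they are the fixed identifications $\Vit_s(L)=A_s$.

\emph{Generation.} The algebra $\cE$ is $n$-Calabi--Yau, because $Y$ is smooth and its logarithmic volume form is $\widehat\Gamma$-invariant. The functors $\Vit_s$ are homological epimorphisms by \ref{F2}. So are the functors $\Vit_s\Phi\simeq j_s^*$, being restrictions to open substacks. Finally,
\[
 HH^0(\cE)=\OO(Y)^{\widehat\Gamma}=\textstyle\bigcap_sA_s,
\]
and an element of this intersection which is a unit in every $A_s$ is a unit. By Lemmas~\ref{lem:gen} and~\ref{lem:idem}, $\Phi$ is an equivalence.

\emph{Equivariance.} For $h\in\Z^m$, let $\bar h$ be as in the proof of Lemma~\ref{lem:stack}. Let $L(h)$ be the Lagrangian $[\bar h]L$, together with the constant branches $2\pi\bar h_i$ of $\arg z_i$, $i>m$. These branches trivialize the local systems pulled back from the frozen torus, multiplicatively in the parameter. So $L(h)$ is a $T_{\mathrm{fr}}$-equivariant object. The action on $HW(L(h),L(h'))$ is the $\Z^f$-grading by the winding of the frozen variables along chords.

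The frozen variables have no zeros. So $V_s$ sends a class of degree $v$ to a combination of monomials whose frozen exponent is $v$ plus the frozen part of $\bar h'-\bar h$. By the proof of Lemma~\ref{lem:stack}, this is the grading of $\Hom(\OO(h),\OO(h'))$ by degree in $y_{m+1},\dots,y_n$.

Choose one $h$ for each element of $\Gamma$, with $h=0$ for the identity. Both categories are then perfect modules over the same $\Z^f$-graded ordinary algebra, with $T_{\mathrm{fr}}$ acting through the grading. The bimodule isomorphisms above respect the gradings as well. Since these algebras and bimodules lie in cohomological degree zero, there is no further coherence to check. So $\Phi$ and the seed comparisons are equivariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:peel}, a sub-peelable matrix satisfies the hypotheses of Theorem~\ref{thm:general}.
\end{proof}

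\end{document}
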